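\documentclass[12pt, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\exend}{\unskip\nobreak\hfill$\circ$}
\newcommand{\defend}{\unskip\nobreak\hfill$\triangleleft$}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\RBS}{\operatorname{RBS}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sHom}{\mathcal{H}om}
\renewcommand{\epsilon}{\varepsilon}
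\renewcommand{\phi}{\varphi}

\begin{document}

\title[Unstable K-theory of function fields]{The unstable algebraic K-theory of function fields at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a field of transcendence degree one over $\F_p$. We prove that the unstable K-theory $|\RBS(F^n)|$ agrees $p$-locally with $K(F)$ in every rank $n\geq 1$, and that $SL_n(F)$ has the $\Z_{(p)}$-homology of a point. We deduce this from a theorem on arithmetic groups: in the mod $p$ homology of their reductive Borel--Serre categories, the Hecke operator $T_f$ depends polynomially on $f$. The main technique is to deform a Hecke correspondence through moduli of stable pairs.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Unstable algebraic K-theory}

To a finitely generated projective module $M$ over a ring $A$, Clausen and {\O}rsnes Jansen \cite{COJ} attach a category $\RBS(M)$ of flags in $M$, together with maps
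$$BGL(M)\rightarrow |\RBS(M)|\rightarrow K(A).$$
The anima in the middle is their model for unstable algebraic K-theory. The evidence for this model is strongest over a finite field of characteristic $p$. There $GL(M)$ has complicated mod $p$ homology, the components of $K(A)$ have none, and $|\RBS(M)|$ sides with K-theory in every rank. Over an infinite field they identify $|\RBS(M)|$ with the plus construction. This does not compute it, and it leaves open whether the agreement at $p$ is an accident of finite fields.

\medskip

We show that it is not. The agreement persists for the next class of fields, which includes all global function fields and their algebraic closures.

\begin{theorem}\label{main}
Let $F$ be a field of transcendence degree one over $\F_p$ and let $n\geq 1$. For $i\geq 2$, every element of $\pi_i|\RBS(F^n)|$ has finite order prime to $p$. The maps
$$BF^\times=|\RBS(F)|\rightarrow|\RBS(F^n)|\rightarrow K(F)$$
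are isomorphisms on $\pi_1$, and on $\pi_i\otimes\Z_{(p)}$ for all $i\geq 2$.
\end{theorem}

So at the prime $p$ these fields have no unstable range at all. In terms of group homology, the result reads as follows.

\begin{theorem}\label{groups}
Let $F$ be a field of transcendence degree one over $\F_p$ and let $n\geq 1$. Then:
\begin{enumerate}
\item $H_j(SL_n(F);\Z_{(p)})=0$ for all $j>0$;
\item the determinant induces $H_*(GL_n(F);\F_p)\cong\Lambda^*(F^\times\otimes\F_p)$;
\item if $F$ is perfect, then $GL_n(F)$ has the $\F_p$-homology of a point.
\end{enumerate}
\end{theorem}

Part 3 applies to $\overline{\F_p(t)}$. It is the counterpart, at the characteristic, of the prediction of the Friedlander--Milnor conjecture \cite{FM} for the other primes.

\begin{remark}
The hypothesis on $F$ cannot be dropped. The class $d\log x\wedge d\log y$ shows that $K_2(\F_p(x,y))/p\neq 0$, so Theorem \ref{main} and parts 1 and 2 of Theorem \ref{groups} fail in transcendence degree two. Part 3 may well hold for all infinite perfect fields, but we do not prove this. We also say nothing about torsion prime to $p$.\exend
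\end{remark}

Both theorems come from a statement about arithmetic groups. Let $X$ be a smooth connected projective curve over $\F_p$, let $S$ be a nonempty finite set of closed points, and let $A$ be the ring of functions on $X\smallsetminus S$. The determinant defines a covering $\RBS^1(A^n)$ of $\RBS(A^n)$ with group $A^\times$, and there is a map
$$\iota\colon BSL_n(A)\rightarrow|\RBS^1(A^n)|.$$
For nonzero $f\in A$, summing over the submodules of $A^n$ with determinant $fA$ defines a Hecke operator $T_f$ on the homology of $SL_n(A)$. We put $T_0=0$.

\begin{theorem}\label{hecke}
There is a constant $\delta$, depending only on $A$ and $n$, with the following property. For all $j>0$ and $\alpha\in H_j(SL_n(A);\F_p)$, the function
$$A\rightarrow H_j(|\RBS^1(A^n)|;\F_p),\qquad f\mapsto\iota_*T_f\alpha,$$
is polynomial of degree at most $\delta$ on the $\F_p$-vector space $A$.
\end{theorem}

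A polynomial of bounded degree on an infinite-dimensional space cannot vanish at the origin and take only values which are $n$th roots of unity elsewhere. After passing to the fraction field, however, the $T_f$ with $f\neq 0$ act through the group $F^\times/F^{\times n}$. This conflict is what forces the homology of $SL_n(F)$ to vanish.

\subsection{The reductive Borel--Serre category and stable pairs}

The homology of $SL_n(A)$ can be computed from a building whose points are parabolic bundles $E$ on $X$. The Hecke operators send $E$ to a sum over injective maps $\phi\colon a\rightarrow E$, with $a$ of fixed determinant. Such a pair $(a,\phi)$ is stable in the sense of Bradlow \cite{Br} at one extreme of a real stability parameter. As the parameter moves, the moduli space of stable pairs undergoes the flips of Thaddeus \cite{Th}. At the other extreme it only remembers a semistable bundle $a$, and the isomorphism class of $E$ has been forgotten.

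\medskip

We turn this deformation into a homotopy from a sum of Hecke operators to a constant map. At each wall, whole families of pairs with the same Jordan--H\"older factors appear or disappear. As subsets of the quotient of the building, these families jump. In the reductive Borel--Serre category they do not, because there a filtered object is connected to its associated graded. Two facts make this work modulo $p$. First, the category of flags with given Jordan--H\"older factors is $\F_p$-acyclic (Proposition \ref{devissage}). Second, the weighted number of pairs which collapse at a wall is the correct one modulo $p$ (Proposition \ref{wall}). Thus $\RBS$ is needed in the proof even of Theorem \ref{groups}, whose statement does not mention it.

\subsection{Comparison with previous work}

With rational coefficients, Theorem \ref{groups} is due to Harder \cite{Ha}, and we use his result. With $\F_p$-coefficients, its stable form follows from the theorem of Geisser and Levine \cite{GL}. Homological stability \cite{NS} then gives the homology of $GL_n(F)$ in degrees at most $n$; see \cite{OJ} for stability results on $\RBS$. Beyond this range we know only of results in low degree, notably Hutchinson's work on $H_3(SL_2)$ \cite{Hu}. For infinite algebraic extensions of $\F_p$, the vanishing goes back to Quillen \cite{Q}. The book \cite{Kn} surveys the subject. Our argument uses no motivic cohomology, so it also gives a new proof that $K_i(F)$ is uniquely $p$-divisible for $i\geq2$ and $F$ as above.

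\medskip

Proposition \ref{devissage} extends the finite field theorem \cite[Theorem 1.4]{COJ}, and Yuan's parallel theorem for partial K-theory \cite{Y}. Like those, it rests on the projectivity of the Steinberg module. Varying the stability parameter to connect a Quot scheme with a moduli space of bundles is an idea of \cite{Th,BDW}. The inversion of the Harder--Narasimhan identity in Proposition \ref{wall} follows Reineke's use of Hall algebras \cite{Re}.

\medskip

Theorem \ref{hecke} can be seen as a homological, mod $p$ form of the theorem of Godement and Jacquet \cite{GJ} that the standard $L$-function of a cusp form has no pole. For $n=2$ it is close in spirit to B\"ockle's Hecke characters for Drinfeld modular forms \cite{Bo}, and to P\'al's result that $p$ is not an Eisenstein prime for Drinfeld modular curves of prime level \cite{Pa}. We do not use these works.

\subsection{Conventions and notation}

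We write $|\mathcal C|$ for the anima of a category $\mathcal C$. Homology has $\F_p$-coefficients unless we say otherwise. Dimensions of cohomology groups, and degrees of points and divisors, are taken over $\F_p$.

\medskip

A function $g\colon U\rightarrow H$ between $\F_p$-vector spaces is \emph{polynomial of degree at most $\delta$} if on each finite-dimensional subspace it is given by a polynomial of degree at most $\delta$ in linear coordinates. For finite $U$ we use the following two facts, which follow by summing monomials.
\begin{enumerate}
\item[(P1)] If $\deg g<(p-1)\dim U$, then $\sum_{u\in U}g(u)=0$.
\item[(P2)] If $\sum_{u\in U}\Psi(u)g(u)=0$ for all $\Psi\colon U\rightarrow\F_p$ of degree less than $N$, then $g=0$ or $\deg g\leq(p-1)\dim U-N$.
\end{enumerate}
In particular, the indicator function of $U\smallsetminus\{0\}$ has degree $(p-1)\dim U$.

\section{Flags in categories of finite length}

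\subsection{Lists and flags}

Let $\mathscr E$ be an exact category. We use the category $M_{\mathscr E}$ of \cite[\S 7.2]{COJ}. Its objects are the finite lists $(x_1,\ldots,x_l)$ of nonzero objects of $\mathscr E$. A morphism to $(x'_1,\ldots,x'_{l'})$ consists of a flag in each $x_i'$, and an identification of the concatenated associated gradeds with the source list. All morphisms are monomorphisms, and the slice category over a list is the poset of tuples of flags in its entries. An exact functor $\mathscr E\rightarrow\mathscr E'$ induces a functor $M_{\mathscr E}\rightarrow M_{\mathscr E'}$, which deletes the entries that become zero. For the category of finitely generated projective $A$-modules, $M_{\mathscr E}$ is equivalent to the disjoint union of the categories $\RBS(M)$.

\begin{definition}
Let $A$ be a Dedekind domain or a field. An object of $\RBS^1(A^n)$ is a list $(M_1,\ldots,M_l)$ of nonzero projective modules of total rank $n$, together with a generator $\omega$ of $\bigotimes_i\det M_i$. A morphism is a morphism of lists whose induced isomorphism of determinants respects the generators.\defend
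\end{definition}

A projective $A$-module with trivial determinant is free. So $\RBS^1(A^n)$ is a covering of $\RBS(A^n)$, with $A^\times$ acting by scaling $\omega$. Its lists of length one form a groupoid equivalent to $BSL_n(A)$, and this defines $\iota$.

\subsection{D\'evissage}

Call an abelian category \emph{finite} if it is $\F_p$-linear, its objects have finite length, and its Hom sets are finite. The endomorphisms of a simple object $s$ then form a finite field $k_s$, and every object has finitely many subobjects.

\begin{proposition}\label{devissage}
Let $\mathcal A$ be a finite abelian category. Let $R$ be a covering of a union of components of $M_{\mathcal A}$, whose group is finite abelian of order prime to $p$. Then $H_j(|R|)=0$ for $j>0$.
\end{proposition}

\begin{proof}
Extend scalars to $\overline\F_p$ and decompose under the covering group. It then suffices to show that $H_j(|M|;\mathcal L)=0$ for $j>0$, where $\mathcal L$ is a local system of lines over $\overline\F_p$, and $M\subset M_{\mathcal A}$ consists of the lists in which each simple object $s$ has a fixed total Jordan--H\"older multiplicity $m_s$.

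\medskip

Call a list \emph{reduced} if each entry is a sum of pairwise non-isomorphic simple objects. Let $U_l\subset M$ be the full subcategory of lists which are reduced or have length at least $l$. It is left closed. All morphisms between objects of $U_l\smallsetminus U_{l+1}$ are isomorphisms. By the pushout criterion of \cite[\S 2.5]{COJ}, applied as in \cite[\S 5]{COJ}, the relative homology is therefore
$$H_*(|U_l|,|U_{l+1}|;\mathcal L)=\bigoplus_x H_*\big(\Aut(x);\widetilde C_{*-1}(\partial_x)\otimes\mathcal L\big).$$
Here $x=(x_1,\ldots,x_l)$ runs over the isomorphism classes of non-reduced lists of length $l$, and $\partial_x$ is the poset of proper refinements of $x$. This is the join of the posets $T(x_i)$ of proper nonzero subobjects of the $x_i$.

\medskip

If some $x_i$ is not semisimple, its socle $\sigma$ lies in $T(x_i)$, and $y\supset y\cap\sigma\subset\sigma$ contracts $T(x_i)$. If all $x_i$ are semisimple, then $\Aut(x)$ is a product of general linear groups over the fields $k_s$, at least one of which has rank $\geq 2$. By the Solomon--Tits theorem, the reduced homology of $\partial_x$ is the tensor product of their Steinberg modules, placed in a single degree. Its twist by $\mathcal L$ is projective, irreducible and of dimension greater than one \cite{Hum}, so has no group homology. Hence all the relative groups vanish, and we may replace $M$ by its subcategory of reduced lists.

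\medskip

In a reduced list, number the copies of each $s$ in order of appearance. This identifies the subcategory with $\Pi\times B\big(\prod_s(k_s^\times)^{m_s}\big)$. Here $\Pi$ is the poset of ordered partitions of the set of pairs $(s,i)$ with $1\leq i\leq m_s$, in which $(s,i)$ comes strictly before $(s,i+1)$. Equivalently, $\Pi$ is the poset of those faces of the braid arrangement which lie in the open convex cone $\{t_{s,i}<t_{s,i+1}\}$. So $\Pi$ is contractible. The group has order prime to $p$, and the claim follows.
\end{proof}

For $x$ in a finite abelian category, let $m(x)$ be the value at $(0,x)$ of the M\"obius function of the lattice of subobjects of $x$.

\begin{lemma}\label{mobius}
If $x$ is not semisimple, then $m(x)=0$. If $x$ is semisimple, then $\pm m(x)$ is the largest power of $p$ dividing $|\Aut(x)|$. In both cases $m(x)/|\Aut(x)|\in\Z_{(p)}$.
\end{lemma}

\begin{proof}
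The number $m(x)$ is the reduced Euler characteristic of $T(x)$, which we saw is contractible in the first case. For $x=\bigoplus s^{m_s}$ it equals $\prod_s(-1)^{m_s}|k_s|^{\binom{m_s}{2}}$.
\end{proof}

\section{Background on parabolic bundles}

From now on $X$ is a smooth connected projective curve over $\F_p$ with function field $F$. We put $h=\dim H^0(X,\cO_X)$, so that $\chi(\cO_X)\leq h\leq\deg v$ for every closed point $v$. We describe parabolic bundles by norms, written additively; see \cite{GI} for the local facts.

\subsection{Norms}

A \emph{norm} on a finite-dimensional $F_v$-vector space $U$ is a function $\nu\colon U\rightarrow\R\cup\{\infty\}$ which admits an \emph{orthogonal} basis $(e_i)$, meaning that
$$\nu\Big(\sum x_ie_i\Big)=\min_i\big(v(x_i)+\nu(e_i)\big).$$
Its \emph{weights} are the classes of the $\nu(e_i)$ in $\R/\Z$, counted with multiplicity. The line $\det U$ has the norm $\nu(e_1\wedge\cdots\wedge e_r)=\sum\nu(e_i)$. Subspaces and quotients inherit norms, and each subspace has an orthogonal complement.

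\begin{definition}
A \emph{parabolic bundle} $a$ is a finite-dimensional $F$-vector space $V_a$ with a norm $\nu_v$ on each completion, such that a basis of $V_a$ is orthogonal with values $0$ for almost all $v$. A morphism is a linear map $\phi$ with $\nu_v\circ\phi\geq\nu_v$ for all $v$. A short exact sequence is a subspace together with its quotient, both with the inherited norms. We put
$$\deg a=\sum_v\deg(v)\,\nu_v(\omega),\qquad\mu(a)=\deg a/\rk a,$$
where $\omega$ is any generator of $\det V_a$.\defend
\end{definition}

Degree and weights are additive in short exact sequences. A bijective morphism does not decrease the degree, and preserves it only if it is an isomorphism. Fix the rank, the degree, the weights and a lower bound for the slopes of quotients. Then there are finitely many isomorphism classes of parabolic bundles with these data, by the corresponding fact for vector bundles over a finite field.

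\medskip

The linear maps $V_a\rightarrow V_b$ which satisfy the norm inequality at the points of an open set form a vector bundle $\sHom(a,b)$ on $X$. Its $H^0$ is the set of morphisms. Since short exact sequences split locally, its $H^1$ classifies the extensions of $a$ by $b$. Let $\alpha_{v,i}$ and $\beta_{v,j}$ be the weights of $a$ and $b$, and let $\{\cdot\}\in[0,1)$ denote the fractional part. Orthogonal bases and Riemann--Roch give the following formula for $\chi(a,b):=\chi(\sHom(a,b))$:
\begin{equation}\label{RR}
\begin{split}
\chi(a,b)={}&\rk a\deg b-\rk b\deg a+\rk a\rk b\,\chi(\cO_X)\\
&-\sum_v\deg(v)\sum_{i,j}\{\beta_{v,j}-\alpha_{v,i}\}.
\end{split}
\end{equation}

\subsection{Buildings and specialisation}

Let $e$ be the standard generator of $\det F^n$. The norms $\nu$ on $F_v^n$ with $\nu(e)=0$ form the Bruhat--Tits building $\mathcal B_v$ of $SL_n(F_v)$, which is contractible. Each of them has an orthogonal basis whose values form a uniquely determined point of the simplex
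$$\Delta=\Big\{t_1\leq\cdots\leq t_n\leq t_1+1,\ \sum t_i=0\Big\}.$$
We call this point the \emph{type} of $\nu$. Every closed chamber maps isomorphically onto $\Delta$.

\begin{construction}\label{specialise}
Let $\nu\in\mathcal B_v$ lie in the closure of the facet containing $\nu'$, and let $t$ and $t'$ be their types. The rule
$$\kappa(t'_i+k)=t_i+k,\qquad k\in\Z,$$
is well defined and weakly increasing, and $\nu=\kappa\circ\nu'$. If $\lambda'$ is any norm whose weights are among the $t_i'$, then $\kappa\circ\lambda'$ is a norm with the same orthogonal bases. We call it the \emph{specialisation} of $\lambda'$. Specialisation is transitive. It respects morphisms, subspaces and quotients. If $\lambda'$ has exactly the weights of $\nu'$, it also preserves the norm on the determinant, because $\sum t_i=\sum t'_i$.\exend
\end{construction}

\begin{lemma}\label{refine}
In this situation, let $\lambda$ be a norm on a space $U$ with the same weights as $\nu$. Let $\phi\colon U\rightarrow F_v^n$ be a linear map with $\nu\circ\phi\geq\lambda$. Consider the norms $\lambda'$ on $U$ which have the same weights as $\nu'$ and satisfy $\kappa\circ\lambda'=\lambda$ and $\nu'\circ\phi\geq\lambda'$. Their number is $1$ modulo $p$.
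\end{lemma}

\begin{proof}
Choose a real representative $\beta$ of each distinct weight of $\nu$. The spaces $\operatorname{gr}_\beta\lambda=\{\lambda\geq\beta\}/\{\lambda>\beta\}$ and $\operatorname{gr}_\beta\nu$ have the same dimension over the residue field, and $\phi$ induces a map $\bar\phi$ between them. The norm $\nu'$ defines a flag $G_1\subset G_2\subset\cdots$ in $\operatorname{gr}_\beta\nu$. To give $\lambda'$ is to give, for each $\beta$, a flag $G'_1\subset G'_2\subset\cdots$ in $\operatorname{gr}_\beta\lambda$ with $\dim G'_i=\dim G_i$ and $G'_i\subset\bar\phi^{-1}G_i$. We have $\dim\bar\phi^{-1}G_i\geq\dim G_i$. So, once $G'_{i-1}$ is chosen, the choices of $G_i'$ form a nonempty Grassmannian over a finite field. Such a Grassmannian has $1$ point modulo $p$.
\end{proof}

\begin{lemma}\label{degree}
Let $\nu\in\mathcal B_v$ and let $k\geq0$ be an integer. The number of norms $\lambda\leq\nu$ with the same weights as $\nu$ and with $\lambda(e)=-k$ is $1$ modulo $p$.
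\end{lemma}

\begin{proof}
By Lemma \ref{refine} we may specialise to a vertex. There we are counting sublattices of colength $k$ in a lattice. Their number is the coefficient of $u^k$ in $\prod_{i=0}^{n-1}(1-p^{i\deg v}u)^{-1}$.
\end{proof}

\section{Wall-crossing for stable pairs}\label{wallsection}

\subsection{Triples}

Let $S$ and $A$ be as in the introduction, let $n\geq2$, and put $\Gamma=SL_n(A)$. We regard a point of $\mathcal B=\prod_{v\in S}\mathcal B_v$ as a parabolic bundle $E$ of degree zero on $F^n$, using the standard norm at the points outside $S$. Choose a set $S_0$ of $n$ closed points outside $S$, and put
$$C=2n\Big(|\chi(\cO_X)|+\sum_{v\in S\cup S_0}\deg v\Big).$$
The set $S_0$ will serve to make a certain extension group nonzero even in genus zero. Throughout this section we also fix:
\begin{enumerate}
\item an effective divisor $D=\sum D_v\,v$ supported on $S$, with space of sections $L=H^0(X,\cO(D))\subset A$;
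\item a function $\Psi\colon L\rightarrow\F_p$ of degree less than $(p-1)(\deg D-C)$;
\item a $\Gamma$-stable cocompact subcomplex $Y\subset\mathcal B$ containing a chamber.
\end{enumerate}
Put $d_v=D_v$ for $v\notin S_0$ and $d_v=(n-1)/2$ for $v\in S_0$. Define $\mu_1<0$ by
$$n\mu_1=-\sum_vd_v\deg v.$$
By cocompactness there is $b\geq 0$ such that all subspaces of all $E\in Y$ have degree at most $b$. Choose $\mu_0<n\mu_1-b$, and let $Z=Y\times[\mu_0,\mu_1]$.

\begin{definition}
Let $z=(E,\mu)\in Z$. A \emph{triple} at $z$ is $x=(a,W,\phi)$, where $a$ is a parabolic bundle, $W$ is a finite-dimensional $\F_p$-vector space, and $\phi\colon a\rightarrow E\otimes_{\F_p}W$ is a morphism. Morphisms and short exact sequences of triples are defined componentwise. We put
$$\theta_z(x)=\deg a-\mu\rk a-n(\mu_1-\mu)\dim W.$$
The \emph{slope} of a nonzero triple is $\theta_z(x)/(\rk a+\dim W)$. A triple is \emph{semistable} if no subobject has larger slope.\defend
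\end{definition}

Here and below, subobjects and quotients carry the inherited norms. Forgetting the norms is a faithful exact functor to an abelian category, and it is bijective on subobjects. A morphism which it makes invertible does not decrease $\theta_z$, and preserves $\theta_z$ only if it is an isomorphism. So the usual Harder--Narasimhan formalism applies \cite{An}:
\begin{enumerate}
\item every triple has a unique filtration with semistable graded pieces of strictly decreasing slopes;
\item there are no nonzero maps from a semistable triple to one of smaller slope which is also semistable;
\item the semistable triples of a given slope, together with $0$, form a finite abelian category, which is closed under extensions.
\end{enumerate}
We write $\mathcal A_z$ for the category in 3 of slope zero.

\begin{definition}
A \emph{rigidified list} at $z$ is a list of nonzero triples $(a_i,W_i,\phi_i)$ together with generators $w$ and $\omega$, such that:
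\begin{enumerate}
\item $\bigoplus W_i$ is a line with generator $w$, and $\sum\rk a_i=n$;
\item at $v\notin S_0$, the weights of $\bigoplus a_i$ are those of $E$;
\item at $v\in S_0$, the weights of $\bigoplus a_i$ are $0,-\frac1n,\ldots,-\frac{n-1}n$;
\item $\omega$ generates $\bigotimes\det V_{a_i}$, and $\nu_v(\omega)=-d_v$ for all $v$.
\end{enumerate}
Let $R(z)$ be the category of rigidified lists with entries in $\mathcal A_z$. Its morphisms are the morphisms of $M_{\mathcal A_z}$ which respect $w$ and $\omega$.\defend
\end{definition}

The total degree of a rigidified list is $n\mu_1$, so its total $\theta_z$ is zero. The category $R(z)$ is a covering of a union of components of $M_{\mathcal A_z}$, with group $\F_p^\times\times H^0(X,\cO_X)^\times$. By Proposition \ref{devissage},
\begin{equation}\label{discrete}
H_j(|R(z)|)=0\quad\text{for }j>0.
\end{equation}

To a parabolic bundle $a$ we attach the projective $A$-module
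$$M(a)=\{y\in V_a:\nu_v(y)>-1\text{ for all }v\notin S\}.$$
This is an exact functor. For a rigidified list, conditions 2, 3 and 4 show that $\omega$ generates $\bigotimes\det M(a_i)$. We obtain a functor
\begin{equation}\label{cocone}
R(z)\rightarrow\RBS^1(A^n).
\end{equation}

For a rigidified triple $x$, that is, a rigidified list of length one, we identify $W$ with $\F_p$ using $w$. We then define $\det x\in F$ by
$$(\Lambda^n\phi)(\omega)=\det(x)\,e.$$
We have $\phi(M(a))\subset A^n$, and $v(\det x)\geq-D_v$ for $v\in S$. Hence $\det x\in L$.

\subsection{Walls}

Suppose that $z=(E,\mu)$ has type $(t_{v,i})\in\Delta^S$. The value of $\theta_z$ on any subquotient of an entry of a rigidified list has the form
\begin{equation}\label{walls}
\sum_{v\in S}\deg(v)\sum_{i\in I_v}t_{v,i}+j\mu+k,
\end{equation}
where $I_v\subset\{1,\ldots,n\}$, $j$ is an integer with $|j|\leq n$, and $k\in\frac1{2n}\Z$. If we specialise the norms, the value of $\theta$ is given by the same affine function of $(t,\mu)$.

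\medskip

Subdivide the polytope $\Delta^S\times[\mu_0,\mu_1]$, with its faces, along the zero loci of the nonconstant functions \eqref{walls}. Only finitely many of these loci meet it. Pulling back gives a $\Gamma$-invariant decomposition of $Z$ into relatively open convex \emph{cells}. Each function \eqref{walls} has constant sign on a cell.

\medskip

Let $z$ lie in the closure of the cell of $z'$. Applying Construction \ref{specialise} at each $v\in S$ turns rigidified lists at $z'$ into rigidified lists at $z$. If a function \eqref{walls} is zero at $z'$, or is nonpositive at $z'$, then the same holds at $z$. So we get a functor
$$\kappa\colon R(z')\rightarrow R(z),$$
which is an isomorphism when $z$ and $z'$ lie in the same cell. We write $R(c)$ for $R(z)$, where $z$ is the point of the cell $c$ lying over the barycentre of its image.

\medskip

The group $\Gamma$ acts on triples by composing with $\phi$. Neither this action nor $\kappa$ changes $M(a)$, $\omega$ or $\det x$. So the functors \eqref{cocone} are strictly compatible with both.

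\subsection{Fundamental classes}

Let $\mathcal G$ be a groupoid with finitely many isomorphism classes and finite automorphism groups, and let $g$ be a function on its isomorphism classes. We write
$$\int_{\mathcal G}g=\sum_xg(x)/|\Aut(x)|.$$
Let $\mathcal G_z\subset R(z)$ be the groupoid of lists of length one. It has finitely many isomorphism classes, because semistability forces every quotient of $a$ to have slope at least $\mu$. In the formulas below we lift the values of $\Psi$ to integers.

\begin{definition}
The \emph{fundamental class} $[z]\in H_0(|R(z)|)$ is the reduction modulo $p$ of
$$\int_{x\in\mathcal G_z}m(x)\,\Psi(\det x)\cdot[x].$$
Here $m(x)$ is computed in $\mathcal A_z$, and $[x]$ is the component of $R(z)$ containing $x$.\defend
\end{definition}

Each term lies in $\Z_{(p)}\cdot[x]$ by Lemma \ref{mobius}, since the automorphisms of a rigidified triple form a subgroup of those of the triple. The fundamental classes are $\Gamma$-invariant, and they depend only on the cell of $z$. The next proposition is the heart of the paper.

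\begin{proposition}\label{wall}
If $z$ lies in the closure of the cell of $z'$, then $\kappa_*[z']=[z]$.
\end{proposition}

\begin{proof}
We may move $z'$ within its cell. Let $\eta>0$ be a lower bound for the nonzero absolute values at $z$ of the functions \eqref{walls}. These functions have finitely many linear parts. So we can take $z'$ so close to $z$ that each of them changes by less than $\eta/(n+2)$ between the two points. From now on, slopes and semistability refer to $z'$.

\medskip

Let $\mathcal G'$ be the groupoid of rigidified triples $x$ at $z'$ for which $\kappa x$ lies in $\mathcal A_z$. Fix a component $\sigma$ of $R(z)$, and put
$$I=\int_{x\in\mathcal G',\ [\kappa x]=\sigma}m(\kappa x)\,\Psi(\det x).$$
We will evaluate $I$ modulo $p$ in two ways.

\medskip

\emph{Step 1: $I$ is congruent to the coefficient of $\sigma$ in $[z]$.} The fibre of $\mathcal G'\rightarrow\mathcal G_z$ over a triple is the set of ways of refining its norms at the points of $S$. By Lemma \ref{refine} this set has $1$ element modulo $p$. So $I$ is obtained from the sum defining that coefficient by multiplying each term by an integer congruent to $1$. Those terms lie in $\Z_{(p)}$, which gives the claim.

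\medskip

\emph{Step 2: M\"obius inversion.} For $x\in\mathcal G'$, let $P$ be the finite lattice of subobjects of $\kappa x$ in $\mathcal A_z$. We view its elements as subobjects of $x$.

Let $y$ be the quotient of two nested elements of $P$. Let $y'\subset y$ be a nonzero subobject whose slope is at least that of $y$. Since $\theta_z(\kappa y)=0$, the slope of $y$ exceeds $-\eta/(n+2)$. Thus $\theta_{z'}(y')>-(n+1)\eta/(n+2)$, and so $\theta_z(\kappa y')>-\eta$. As $\kappa y\in\mathcal A_z$, this forces $\theta_z(\kappa y')=0$. Therefore the Harder--Narasimhan filtration of $y$ comes from elements of $P$. If $y$ is semistable, so do all its subobjects of the same slope.

Now work in the incidence algebra of $P$, and let $\zeta$ be the constant function $1$ on intervals. For $\lambda\in\R$, let $\zeta_\lambda$ be the indicator function of the intervals whose quotient is zero or semistable of slope $\lambda$. Existence and uniqueness of Harder--Narasimhan filtrations say that $\zeta$ is the product of the $\zeta_\lambda$, taken in order of decreasing $\lambda$. The inverse of $\zeta_\lambda$ is supported on the same intervals as $\zeta_\lambda$. Its value on such an interval is $m$ of the quotient, computed among the semistable triples of slope $\lambda$. Inverting the product gives
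\begin{equation}\label{inversion}
m(\kappa x)=\sum m(x_1)\cdots m(x_l).
\end{equation}
The sum is over all filtrations of $x$ by elements of $P$ whose graded pieces $x_1,\ldots,x_l$, listed from the bottom, are semistable of strictly \emph{increasing} slopes.

\medskip

\emph{Step 3: summing over extensions.} Substitute \eqref{inversion} into $I$, and collect terms according to the rigidified list $\underline x=(x_1,\ldots,x_l)$. The flag connects $\kappa x$ to $\kappa\underline x$ in $R(z)$, so the condition $[\kappa x]=\sigma$ depends only on $\underline x$. Conversely, suppose that all $\kappa x_i$ lie in $\mathcal A_z$. Then every filtered triple with associated graded $\underline x$ lies in $\mathcal G'$, and its filtration lies in $P$.

Such a filtered triple has no nontrivial automorphism inducing the identity on $\underline x$. Indeed, there are no nonzero maps $x_{i'}\rightarrow x_i$ for $i'>i$. So these filtered triples form a finite set $\mathcal E(\underline x)$, and
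$$I=\sum_{\underline x}\frac{m(x_1)\cdots m(x_l)}{|\Aut(\underline x)|}\,J(\underline x),\qquad J(\underline x)=\sum_{x\in\mathcal E(\underline x)}\Psi(\det x).$$
The fractions lie in $\Z_{(p)}$ by Lemma \ref{mobius}. The terms with $l=1$ add up to the coefficient of $\sigma$ in $\kappa_*[z']$. It remains to show that $p$ divides $J(\underline x)$ when $l\geq2$.

\medskip

\emph{Step 4: the terms with $l\geq 2$.} Fix the quotient $u=x/x_1$, with its filtration. The elements of $\mathcal E(\underline x)$ with this quotient form the $\F_p$-vector space $\Ext^1(u,x_1)$ of extensions. We show that the sum of $\Psi(\det x)$ over this space vanishes modulo $p$. Write $z'=(E,\mu)$, $x_1=(a_1,W_1,\phi_1)$ and $u=(a_u,W_u,\phi_u)$. The slopes increase and the total $\theta_{z'}$ is zero, so
$$\theta_{z'}(x_1)<0<\theta_{z'}(u).$$

Suppose first that $W_1=0$. Then $a_1\neq0$ lies in the kernel of $\phi$, so $\det x=0$ for every extension. It therefore suffices to show that $\Ext^1(u,x_1)=H^1(X,\sHom(a_u,a_1))$ is nonzero. Since $\mu\leq\mu_1$, the displayed inequalities give $a_u\neq0$ and $\mu(a_1)<\mu<\mu(a_u)$. At a point of $S_0$, the weights of $a_1$ and $a_u$ are disjoint subsets of $\frac1n\Z/\Z$, so each fractional part in \eqref{RR} is at least $1/n$. The $n$ points of $S_0$ thus contribute at least $h\rk a_u\rk a_1$ to the last sum in \eqref{RR}. As $\chi(\cO_X)\leq h$, we get $\chi(a_u,a_1)<0$, as required.

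Suppose next that $W_1=\F_p$, so that $W_u=0$ and $r=\rk a_u\geq1$. An extension is now an extension $a$ of $a_u$ by $a_1$, together with a morphism $\phi\colon a\rightarrow E$ extending $\phi_1$. By choosing local splittings of $a$, we see that
$$\Ext^1(u,x_1)=\mathbb H^1\big(X,\ \sHom(a_u,a_1)\xrightarrow{\ \phi_1\ }\sHom(a_u,E)\big),$$
with the complex placed in degrees $0$ and $1$. Its dimension is at least minus the Euler characteristic of the complex, which is $\chi(a_u,E)-\chi(a_u,a_1)$. We have $\deg E=0$, $\rk a_1=n-r$ and $\deg a_1+\deg a_u=n\mu_1$. So in this difference the degree terms of \eqref{RR} add up to
$$-n\deg a_u-r\deg a_1+(n-r)\deg a_u=-rn\mu_1\geq r\deg D.$$
The remaining terms have total absolute value at most $rC$. Hence
$$\dim\Ext^1(u,x_1)\geq r(\deg D-C).$$
Restriction to the generic point is a linear map from $\Ext^1(u,x_1)$ to $\operatorname{Hom}_F(V_{a_u},F^n/\phi_1V_{a_1})$. It sends an extension to the map $\bar\phi$ induced by $\phi$. If $\phi_1$ is not injective, then $\det x=0$. Otherwise $\det x$ is a fixed multiple of the $r\times r$ determinant of $\bar\phi$. In both cases $\det x$ is a polynomial function of degree at most $r$ from $\Ext^1(u,x_1)$ to $F$. Composing with an $\F_p$-linear retraction $F\rightarrow L$ shows that it is also such a function to $L$. Thus $\Psi(\det x)$ has degree less than
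$$r(p-1)(\deg D-C)\leq(p-1)\dim\Ext^1(u,x_1),$$
and its sum vanishes by (P1).
\end{proof}

\section{\texorpdfstring{$\RBS(F^n)$}{RBS} as unstable algebraic K-theory}

\subsection{Hecke operators}

For nonzero $f\in A$, let $\mathcal T_f$ be the finite $\Gamma$-set of submodules $M\subset A^n$ with $\det M=Afe$. Its cardinality is $1$ modulo $p$, by the lattice count in Lemma \ref{degree} applied at the primes dividing $f$. The rule $M\mapsto(M,fe)$ is a functor from the action groupoid of $\mathcal T_f$ to the groupoid of rank $n$ projective modules with a generator of the determinant. The latter groupoid is equivalent to $B\Gamma$.

\begin{definition}
The \emph{Hecke operator} $T_f$ is the composite
$$H_*(\Gamma)\rightarrow H_*(\Gamma;\F_p[\mathcal T_f])\rightarrow H_*(\Gamma).$$
The first map is induced by the invariant element $\sum_{M\in\mathcal T_f}[M]$, and the second by the functor above.\defend
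\end{definition}

\begin{proposition}\label{identity}
Let $D$, $L$ and $\Psi$ be as in Section \ref{wallsection}. For $j>0$ and $\alpha\in H_j(\Gamma)$ we have
$$\sum_{f\in L}\Psi(f)\,\iota_*T_f\alpha=0.$$
\end{proposition}

\begin{proof}
The building $\mathcal B$ is contractible and is the union of its cocompact $\Gamma$-subcomplexes. So we can choose $Y$ such that $\alpha$ lifts to $H_j(Y_{h\Gamma})$.

Let $\mathcal I$ be the category whose objects are the cells of $Z$, and whose morphisms $c'\rightarrow c$ are the $\gamma\in\Gamma$ with $c\subset\overline{\gamma c'}$. Then $|\mathcal I|\simeq Z_{h\Gamma}\simeq Y_{h\Gamma}$. The categories $R(c)$ form a functor on $\mathcal I$, and \eqref{cocone} is a cocone on it. By Proposition \ref{wall}, the fundamental classes form a natural transformation from the constant functor $\F_p$ to $c\mapsto H_0(|R(c)|)$. Using \eqref{discrete} for the middle isomorphism, we obtain a map
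$$\Theta\colon H_*(|\mathcal I|)\rightarrow H_*\big(\mathcal I;H_0(|R|)\big)\cong H_*\big(\textstyle\varinjlim_{\mathcal I}|R|\big)\rightarrow H_*(|\RBS^1(A^n)|).$$
The cells in the two ends $Y\times\{\mu_0\}$ and $Y\times\{\mu_1\}$ span subcategories $\mathcal I_0$ and $\mathcal I_1$. Both inclusions into $\mathcal I$ are equivalences on anima. We compute $\Theta$ on each end.

\medskip

\emph{The end $\mu_0$.} Let $x=(a,\F_p,\phi)$ be a rigidified triple. Suppose $K=\ker\phi\neq0$. Then $a/K$ injects into $E$, so
$$\deg K\geq n\mu_1-b>\mu_0\geq\mu_0\rk K.$$
Thus the subobject $(K,0,0)$ has $\theta>0$, and $x$ is not semistable. Suppose instead that $\phi$ is injective. Then the proper nonzero quotients of $x$ have the form $(a/a',0,0)$, with $\deg a'\leq b$. The same estimate shows that they all have $\theta>0$, so $x$ is a simple object of $\mathcal A_z$.

The direct sum of the entries of any object of $R(z)$ is a semistable rigidified triple. So all objects of $R(z)$ have length one, and $R(z)$ is equivalent to a set. Identifying $V_a$ with $F^n$ through $\phi$, its elements are the pairs $(f,\lambda)$ of the following kind. The element $f=\det x$ lies in $L\smallsetminus\{0\}$. The family $\lambda=(\lambda_v)$ consists of norms on the $F_v^n$ which are bounded above by those of $E$, have the prescribed weights, and satisfy $\lambda_v(fe)=-d_v$. Each such pair has $m=-1$ and no automorphisms.

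Sending $(f,\lambda)$ to the module $M(a)\subset A^n$ gives a map $R(z)\rightarrow\coprod_f\mathcal T_f$. It is compatible with $\kappa$ and $\Gamma$, and the cocone \eqref{cocone} factors through it up to natural isomorphism. A point in the fibre over $M\in\mathcal T_f$ is given by the following choices. At each $v\in S_0$ we choose a full flag in the reduction of $M$. At each $v\in S$ we choose a norm as in Lemma \ref{degree}, with $k=v(f)+D_v\geq0$. So each fibre has $1$ element modulo $p$, and $[z]$ maps to
$$-\sum_{f\neq0}\Psi(f)\sum_{M\in\mathcal T_f}[M].$$
Hence $\Theta$ sends our lift of $\alpha$ to $-\sum_f\Psi(f)\,\iota_*T_f\alpha$.

\medskip

\emph{The end $\mu_1$.} Here $\theta_z(a,W,\phi)=\deg a-\mu_1\rk a$. So a triple lies in $\mathcal A_z$ if and only if $a$ is zero or a semistable parabolic bundle of slope $\mu_1$.

For a cell $\bar c$ of $\Delta^S\times\{\mu_1\}$, define $R^0(\bar c)$ in the same way as $R(c)$, but using lists of such bundles $a$ and omitting $W$, $\phi$ and $w$. This makes sense because the remaining conditions involve $E$ only through its type. Proposition \ref{devissage} applies to $R^0(\bar c)$ as well. If $c$ lies over $\bar c$, there is a forgetful functor $R(c)\rightarrow R^0(\bar c)$. It is $\Gamma$-invariant and compatible with $\kappa$, and \eqref{cocone} factors through it.

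The triple $(0,W,0)$ is a simple subobject of any rigidified triple $x$ in $\mathcal A_z$. So if $m(x)\neq0$, then $x=(0,W,0)\oplus(a,0,0)$. In that case $\det x=0$ and $m(x)=-m(a)$. The image of $[z]$ in $H_0(|R^0(\bar c)|)$ is therefore
$$-\Psi(0)\int_{(a,\omega)}m(a)\cdot[a,\omega],$$
which depends only on $\bar c$. These classes are compatible with specialisation, since $Y$ contains a chamber. It follows that the restriction of $\Theta$ to $\mathcal I_1$ factors through the homology of the poset of cells of $\Delta^S\times\{\mu_1\}$. That poset is contractible, so $\Theta$ vanishes in positive degrees.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hecke}]
For $n=1$ there is nothing to prove, so let $n\geq 2$. The constant $C$ depends only on $A$, $n$ and a choice of $S_0$, which we make once. Every finite-dimensional subspace of $A$ lies in $L=H^0(X,\cO(D))$ for some effective divisor $D$ supported on $S$ with $\deg D>C$. We have $\dim L\leq\deg D+h$. By Proposition \ref{identity} and (P2), the function $f\mapsto\iota_*T_f\alpha$ on $L$ has degree at most
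$$(p-1)(\dim L-\deg D+C)\leq(p-1)(C+h).$$
We take this last number for $\delta$.
\end{proof}

\subsection{The case of function fields}

We use two results from the literature.
\begin{enumerate}
\item For an infinite field $F$, we have $\pi_1|\RBS(F^n)|=F^\times$, and the map $BGL_n(F)\rightarrow|\RBS(F^n)|$ is an isomorphism on homology with all local coefficients \cite[Theorems 1.2 and 1.3]{COJ}. Thus $|\RBS^1(F^n)|$ is the universal cover, and
$$\iota\colon BSL_n(F)\rightarrow|\RBS^1(F^n)|$$
is an isomorphism on integral homology.
\item For $A$ as above, $H_j(SL_n(A);\Q)=0$ when $0<j<(n-1)|S|$ \cite{Ha}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{groups}]
A field of transcendence degree one over $\F_p$ is a filtered union of function fields of curves. So for part 1 we may take $F$ to be the function field of $X$. Then $SL_n(F)$ is the union of the groups $SL_n(A)$ as $S$ grows. It is rationally acyclic by Harder's theorem, so it suffices to prove that it is $\F_p$-acyclic.

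\medskip

Let $j>0$ and put $H=H_j(|\RBS^1(F^n)|)\cong H_j(SL_n(F))$. The group $F^\times$ acts on $H$ by scaling $\omega$. Multiplication by a scalar $\lambda$ on all entries of a list is a natural isomorphism between the identity functor and the action of $\lambda^n$. So the action factors through $F^\times/F^{\times n}$.

Suppose that $\beta\in H$ is nonzero, and choose $A$ such that $\beta$ is the image of some $\alpha\in H_j(SL_n(A))$. Over $F$, each pair $(M,fe)$ with $M\in\mathcal T_f$ becomes $(F^n,fe)$. So the image of $\iota_*T_f\alpha$ in $H$ is
$$|\mathcal T_f|\cdot f\beta=f\beta\qquad(f\neq0).$$
By Theorem \ref{hecke}, the function $A\rightarrow H$ which sends $0$ to $0$ and $f\neq0$ to $f\beta$ has degree at most $\delta$.

This function takes values in the submodule generated by $\beta$. That submodule is isomorphic to a nonzero quotient ring of $\F_p[F^\times/F^{\times n}]$. Choose a homomorphism from this ring to a field $k$. We obtain a function $\psi\colon A\rightarrow k$ of degree at most $\delta$, with $\psi(0)=0$ and $\psi(f)^n=1$ for $f\neq0$. Then $\psi^n$ is the indicator function of $A\smallsetminus\{0\}$, and it has degree at most $n\delta$. But on a finite subspace $U\subset A$ this indicator function has degree $(p-1)\dim U$. As $A$ is infinite-dimensional, this is a contradiction. This proves part 1.

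\medskip

By part 1 and the Hochschild--Serre spectral sequence, the determinant induces an isomorphism $H_*(GL_n(F))\cong H_*(F^\times)$. The group $F^\times$ has no $p$-torsion, so its homology is $\Lambda^*(F^\times\otimes\F_p)$. This gives part 2. If $F$ is perfect, then $F^\times\otimes\F_p=0$, which gives part 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The universal cover $|\RBS^1(F^n)|$ has the integral homology of $SL_n(F)$. By Theorem \ref{groups}, its reduced homology consists of torsion of order prime to $p$. By Serre's form of the Hurewicz theorem, so do its homotopy groups. These are the groups $\pi_i|\RBS(F^n)|$ for $i\geq2$.

The universal cover of a component of $K(F)$ has the homology of $\varinjlim_nSL_n(F)$, so the same conclusion holds for $K_i(F)$ with $i\geq2$. Thus all three anima in the statement have $\pi_i\otimes\Z_{(p)}=0$ for $i\geq2$. Their fundamental groups are compatibly identified with $F^\times$ by the determinant.
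\end{proof}

\begin{remark}
The last step in the proof of Theorem \ref{groups} also says something before inverting primes. Let $k$ be a finite field of characteristic $p$, and let $\alpha\in H_j(SL_n(A);k)$ with $j>0$. Suppose that $\iota_*\alpha\neq0$, and that $\iota_*T_f\alpha=\lambda(f)\,\iota_*\alpha$ for all $f$. Then $\lambda(f)=0$ for some nonzero $f$. Otherwise $\lambda^{|k|-1}$ would be the indicator function of $A\smallsetminus\{0\}$, and would have bounded degree. In particular, no such class has the Hecke eigenvalues of the trivial representation, which are all $1$.\exend
\end{remark}

\end{document}
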